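\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\def\step#1{\subsubsection*{$\bullet$ #1}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\i{\mathrm i}\def\e{\mathrm e}\def\dd{\mathrm d}
\def\id{\mathrm{id}}\def\cR{\mathcal R}
\def\de{\delta}\def\la{\lambda}\def\th{\vartheta}
\def\av#1{\langle #1\rangle}

\begin{document}

\begin{center}
{\LARGE\bf Large-$t$ analysis of a shifted loop operator and the\\[1mm]
lower tail of the asymmetric simple exclusion process}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
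\medskip
We prove that the current of the asymmetric simple exclusion process with step
initial condition obeys a large deviation principle at speed $t^2$. The result
holds for every asymmetry $0<q<1$ and along every space-time ray, and the rate
function is explicit in terms of a theta function. The
Tracy--Widom operator resembles the shifted loop operators of the theory of
operator valued Riemann--Hilbert problems. It becomes positive in an auxiliary
variable, and its eigenvalues are then governed by a scalar
Riemann--Hilbert problem with a shift.

\section{Introduction}

By a shifted loop operator we mean an integral operator on a closed contour whose
kernel is, up to normalisation,
\begin{equation}\label{loop}
U(\la,\mu)=\frac{\alpha(\la)\,\alpha^{-1}(\mu-\i c)}{\la-\mu+\i c}\;.
\end{equation}
Such operators play a central part in the analysis of operator valued
Riemann--Hilbert problems by Its and Kozlowski \cite{IK}. A shifted denominator is
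a Laplace integral over an auxiliary variable $s\in\R^+$. This leads to problems
for operators on $L^2(\R^+,\dd s)$, and \cite{IK} shows that the scalar problem of
this kind reduces to inverting $\id+U$ on a loop. In that work $\alpha$ does not
depend on the large parameter, and $\det[\id+U]$ enters the constant term of the
asymptotics. Here we use a similar integral over an
auxiliary variable to rederive a known determinant identity, in a case where $\alpha$ carries the large parameter.

This case comes from the asymmetric simple exclusion process (ASEP). Particles on
$\Z$ jump one step to the right at rate $1$ and one step to the left at rate
$q\in(0,1)$, and jumps onto occupied sites are suppressed. Initially the occupied
sites are the negative ones. Let $h_t(x)$ be the number of particles in
$[x,+\infty)$ at time $t$. For $v\ge0$ one has, in probability \cite{Lig,TW2},
\begin{equation}\label{LLN}
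\frac{h_t(\lfloor vt\rfloor)}{t}\longrightarrow y_*(v)=\frac{(1-q-v)_+^2}{4(1-q)}\;.
\end{equation}
Tracy and Widom \cite{TW1} expressed the law of $h_t(x)$ through the Fredholm
determinant of the kernel
\begin{equation}\label{TWkernel}
K(\xi,\xi')=\frac{\xi^{-x}\,\e^{t(\xi+q/\xi-1-q)}}{q+\xi\xi'-(1+q)\xi}
\end{equation}
on a large circle. Their substitution $\xi=(1-q\eta)/(1-\eta)$ \cite{TW2} brings it
to the form $\alpha(\eta)\alpha^{-1}(q\eta)/(\eta'-q\eta)$ on a loop around $1$,
with $\alpha(\eta)=(1-\eta)^x\e^{(1-q)t/(1-\eta)}$. This is \eqref{loop} with a
multiplicative shift.

The two tails of $h_t(x)$ have different orders. One slow particle suffices to
reduce the current, so that this tail has speed $t$. It was studied by Das and Zhu
\cite{DZ}. An excess of current requires a macroscopic number of particles to run
fast for a macroscopic time, and the expected speed is $t^2$. It is customary to
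call this the lower tail, because it matches the lower tail of the Tracy--Widom
law. For $q=0$ it was computed by Johansson \cite{Jo} from a Coulomb gas
representation, see also \cite{OT}.

Results at positive temperature are recent. The lower tail of the KPZ equation was
established by Tsai \cite{Ts} and by Cafasso and Claeys \cite{CC}, and a conjecture
for the log-gamma polymer was made in \cite{CM}. The closest works are those of
Das, Liao and Mucciconi on the $q$-deformed polynuclear growth \cite{DLM1} and on
the stochastic six-vertex model \cite{DLM2}. They describe the rate function as a
deconvolution of the value of a variational problem. For the first of these two
models, Cafasso, Mucciconi and Ruzza \cite{CMR} evaluated it in elliptic functions.
The ASEP is a limit of the six-vertex model, but this limit is taken before
$t\to\infty$ and the underlying Coulomb gas then has infinitely many particles. To
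our knowledge, even the existence of the speed $t^2$ rate function of the ASEP has
remained open for every $q\in(0,1)$.

We solve this problem in two steps.
\begin{itemize}
\item First, we move $K$ from the loop to the auxiliary variable $s$, where it
becomes a positive operator. The tail probability is then, up to a factor
$\e^{\mathrm O(t)}$, a normalised product of its first eigenvalues, so that no
deconvolution is needed.
\item Second, we find the size of each eigenvalue from a $g$-function built out of
a scalar Riemann--Hilbert problem with a shift. Thanks to positivity, the min-max
principle takes the place of the local parametrices.
\end{itemize}

The answer is expressed through one function of two variables. Set
$\de=\frac12\ln(1/q)$ and call a pair $(u,L)$ \emph{admissible} if $\de<u\le L$.
For such pairs let
\begin{equation}\label{defT}
T(u,L)=\bigg(\sum_{n\in\Z}\frac1{\varepsilon(u+2nL)}\bigg)^{-1}
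\qquad\text{with}\qquad \varepsilon(w)=2\sqrt q\,\cosh w-1-q\;.
\end{equation}

\begin{theorem}\label{main}
Let $0<q<1$ and $v\ge0$. For every $y>y_*(v)$ there is exactly one admissible pair
such that
\begin{equation}\label{hodo}
\partial_uT(u,L)=v\qquad\text{and}\qquad\partial_LT(u,L)=2y\;.
\end{equation}
The quantity $J(v,y)=v(u-\de)+2y(L-\de)-T(u,L)$ is strictly positive, and for any
integers $x=x(t)$ with $x/t\to v$,
\begin{equation}\label{LDP}
\lim_{t\to\infty}\frac1{t^2}\ln\PP\big[h_t(x)\ge yt\big]=-\Phi(v,y)
\qquad\text{where}\qquad\Phi(v,y)=\int_{y_*(v)}^{y}J(v,y')\,\dd y'\;.
\end{equation}
At $v=0$ one has $J(0,y)=\sup_{L>\de}\big\{2y(L-\de)-T(L,L)\big\}$.
\end{theorem}

Negative velocities are covered as well, since $h_t(-x)$ and $h_t(x)+x$ have the
same law by particle-hole symmetry.

The formula at $v=0$ can be compared with three known results. As
$y\downarrow y_*=(1-q)/4$ it gives $\Phi\sim\frac{4}{3(1-q)}(y-y_*)^3$, which is the
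tail $\e^{-s^3/12}$ of the limit law found in \cite{TW2}. Letting $q\to0$ in it
gives $\Phi=y^2\ln(4y)-\frac32y^2+\frac12y-\frac1{32}$, the value for the totally
asymmetric process. Letting $q\to1$ and then $y\to0$ gives $\Phi\sim\pi^2y^3/12$,
the tail found by Derrida and Gerschenfeld \cite{DG} for the symmetric process. The
last two limits are consistency checks only, as our proof is for $0<q<1$.

Section \ref{S2} reduces the problem to the eigenvalues of a positive operator. In
Section \ref{S3} we solve the auxiliary scalar problem and construct the
$g$-function. Section \ref{S4} derives the eigenvalue asymptotics, and Section
\ref{S5} completes the proof of Theorem \ref{main}. The facts on the theta function
that we use are collected in the Appendix.

\section{The initial spectral problem}\label{S2}

\subsection{Notations}

\begin{itemize}
\item $(\zeta;q)_m=\prod_{j=0}^{m-1}(1-\zeta q^j)$ for $0\le m\le\infty$.
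\item The Riesz measure of a subharmonic function $V$ is $\Delta V/4\pi$. Thus
$U^\sigma(X)=\int\ln|X-w|^2\,\dd\sigma(w)$ has Riesz measure $\sigma$.
\item For a $2\pi\i$-periodic function $f$ we write
$\av f_r=\frac1{2\pi}\int_{-\pi}^{\pi}f(r+\i\theta)\,\dd\theta$.
\item All remainders refer to $t\to\infty$, with $q$, $v$ and $y$ fixed.
\end{itemize}

\subsection{From the loop to the auxiliary variable}

We start from the theorem of \cite{TW1}, written here after reflecting the lattice
and rescaling time. Let $K$ act with the kernel \eqref{TWkernel} on a
counterclockwise circle $|\xi|=R$ with $R$ large, endowed with $\dd\xi/2\pi\i$.
Then, for $m\ge1$,
\begin{equation}\label{TW}
\PP\big[h_t(x)\ge m\big]=\oint\frac{\det[\id-\zeta K]}{(\zeta;q)_m}\,
\frac{\dd\zeta}{2\pi\i\,\zeta}\;,
\end{equation}
where the contour surrounds all the poles. For an integer $x\ge0$, let $M$ be the
operator on $L^2([0,t],\dd s)$ with kernel
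\begin{equation}\label{defM}
M(s,s')=\e^{-\frac{1+q}2(s+s')}(ss')^{x/2}\sum_{n\ge0}\frac{(qss')^n}{n!\,(n+x)!}\;.
\end{equation}

\begin{prop}\label{Pdet}
The operator $M$ is positive, its eigenvalues $\la_1\ge\la_2\ge\dots$ satisfy
$\la_j\le q^{j-1}$, and
\begin{equation}\label{gen}
\EE\big[(\zeta;q)_{h_t(x)}\big]=\det[\id-\zeta M]\;.
\end{equation}
Consequently, if $e_N$ is the $N$-th elementary symmetric function of the $\la_j$,
\begin{equation}\label{sandwich}
(q;q)_\infty\,q^{-N(N-1)/2}\,e_N\;\le\;\PP\big[h_t(x)\ge N\big]\;\le\;
q^{-N(N-1)/2}\,e_N\;.
\end{equation}
\end{prop}

The identity \eqref{gen} is not new. It is a rewriting of the relation between the
ASEP and the discrete Laguerre ensemble due to Borodin and Olshanski \cite{BO}, and
its loop version is in \cite{BCS}. We derive it directly from \eqref{TW}.

\Proof

\step{Positivity}
By the Hille--Hardy formula \cite[\S5.1]{Sz}, the kernel \eqref{defM} equals
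$\sum_{n\ge0}q^n\varphi_n(s)\varphi_n(s')$, where the functions
$\varphi_n\propto s^{x/2}\e^{-(1-q)s/2}L_n^{(x)}((1-q)s)$ are orthonormal in
$L^2(\R^+)$. So $M$ is a compression of a positive operator with eigenvalues $q^n$.
This gives the first two claims.

\step{Removal of the loop}
Put $d=\xi'+q/\xi-1-q$. Conjugation by $\e^{t\xi}$ turns $K$ into
\[
\xi^{-x-1}\frac{\e^{td}}{d}=K_0+K_1\;,\qquad K_0=\frac{\xi^{-x-1}}{d}\;,\qquad
K_1=\xi^{-x-1}\int_0^t\e^{sd}\,\dd s\;.
\]
The ranges of $K_0$ and $K_1$ consist of functions that are holomorphic for
$|\xi|\ge R$ and are $\mathrm O(1/\xi)$ at infinity. The operator $K_0$ annihilates
such functions, as one sees by sending the $\xi'$ contour to infinity. Hence
$K_0^2=K_0K_1=0$, and $\det[\id-\zeta K]=\det[\id-\zeta K_1]$.

The operator $K_1$ factors through $L^2([0,t],\dd s)$. Exchanging the two factors
produces the kernel
\[
\e^{-\frac{1+q}2(s+s')}\oint\xi^{-x-1}\e^{s\xi+qs'/\xi}\frac{\dd\xi}{2\pi\i}
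=(s/s')^{x/2}M(s,s')\;.
\]
The prefactor drops out of the Fredholm series, whence
$\det[\id-\zeta K]=\det[\id-\zeta M]$.

\step{Inversion}
Let $\Delta(\zeta)$ be the difference of the two sides of \eqref{gen}. It is
entire, $\Delta(0)=0$ and $|\Delta(\zeta)|\le2(-|\zeta|;q)_\infty$. The integral of
$(\zeta;q)_h/(\zeta;q)_m$ against $\dd\zeta/2\pi\i\zeta$ over a large circle is $1$
if $h\ge m$ and $0$ otherwise. So \eqref{TW} states that
$\oint\Delta(\zeta)\,\dd\zeta/(\zeta(\zeta;q)_m)=0$ for all $m\ge1$. By induction,
$\Delta(q^{-n})=0$ for all $n\ge0$. The entire function
$\Delta(\zeta)/(\zeta;q)_\infty$ is uniformly bounded on the circles
$|\zeta|=q^{-n-1/2}$ and vanishes at $0$. It is therefore zero.

Finally, the $q$-binomial theorem and \eqref{gen} give
$e_N=q^{N(N-1)/2}\,\EE\binom{h_t(x)}{N}_q$. The $q$-binomial coefficient vanishes
for $h_t(x)<N$ and lies between $1$ and $1/(q;q)_\infty$ otherwise. \qed

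\subsection{The min-max formulation}

From now on $x=\lfloor vt\rfloor$ with $v\ge0$. For an entire function
$f=\sum f_nX^n$ set
\[
\|f\|^2=\sum_{n\ge0}\frac{|f_n|^2}{c_n}\;,\quad c_n=\frac{t^x(qt^2)^n}{n!\,(n+x)!}\;,
\qquad [f]^2=t\int_0^1|f(X)|^2X^x\e^{-t(1+q)X}\dd X\;.
\]
Let $\mathcal H$ be the Hilbert space with norm $\|\cdot\|$. After the substitution
$s=tX$, one has $M=\rho\rho^*$, where $\rho:\mathcal H\to L^2([0,1])$ multiplies by
$(tX^x\e^{-t(1+q)X})^{1/2}$. Hence the $\la_j$ are the min-max values of
$[f]^2/\|f\|^2$ on $\mathcal H$.

The two norms are described by two potentials. Let $\kappa(X)\ge0$ solve
$\kappa(\kappa+v)=q|X|^2$, and put
\begin{equation}\label{QW}
Q(X)=2\kappa+v-v\ln(\kappa+v)\quad(X\in\C),\qquad
W(X)=(1+q)X-v\ln X\quad(0\le X\le1).
\end{equation}
The logarithmic terms are absent when $v=0$. The function $Q$ is radial, continuous
and subharmonic. Away from the origin, $X\partial_XQ=\kappa$ and $\Delta Q>0$. On
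$[0,1]$ one has
\begin{equation}\label{weight}
\e^{-tW}\le X^x\e^{-t(1+q)X}\le\e^{-t'W}\;,
\end{equation}
with $t'=t-1/v$ if $v>0$ and $t'=t$ if $v=0$.

\begin{lemma}\label{Lnorm}
Fix $R>0$. Uniformly in $f\in\mathcal H$ and $|X|\le R$, one has
$|f(X)|^2\le\e^{tQ(X)+\mathrm o(t)}\|f\|^2$. Uniformly over polynomials of degree
at most $t\kappa(R)$, one has
$\|f\|^2\le\e^{\mathrm o(t)}\max_{|X|\le R}|f|^2\e^{-tQ}$.
\end{lemma}

\Proof
For $n=\mathrm O(t)$, Stirling's formula gives $\ln c_n=t\chi(n/t)+\mathrm O(\ln t)$,
where $\chi(a)=a\ln q-a\ln a-(a+v)\ln(a+v)+2a+v$. Moreover
$Q(X)=\max_{a\ge0}\{\chi(a)+a\ln|X|^2\}$, and the maximum is attained at
$a=\kappa(X)$. The first bound follows from $|f(X)|^2\le\|f\|^2\sum c_n|X|^{2n}$,
since the terms of this series decay geometrically beyond an index of order $t$.
For the second bound, estimate $f_n$ by Cauchy's inequality on the circle
$\kappa(X)=n/t$. \qed

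\section{Towards the eigenvalue asymptotics: the $g$-function}\label{S3}

In Sections \ref{S3} and \ref{S4} we fix an admissible pair $(u,L)$ and
\emph{define} $v$ and $y$ by \eqref{hodo}. We also set
\[
l_1=u-\de\;,\quad l_2=2L-u-\de\;,\quad G=\frac{1-q}T\;,\quad D=\frac{1-q}{G^2}\;,
\quad \mu=2yL+vl_1-T\;.
\]
Thus $0<l_1\le l_2$, $l_1+l_2=2L-2\de$ and $T=DG$. Let $\th$ be the theta function
of the Appendix and $Z=\th'/\th$. Write
\[
g(w)=\frac{1-q}{\varepsilon(w)}=\frac{\sinh\de}{\cosh w-\cosh\de}
=\tfrac12\coth\tfrac{w-\de}2-\tfrac12\coth\tfrac{w+\de}2\;.
\]
Then \eqref{A2} and \eqref{A3} give
\begin{equation}\label{G}
G=\sum_{n\in\Z}g(u+2nL)=Z(l_1)+Z(l_2)-1
=2\sum_{m\ge1}\frac{\sinh(m\de)\cosh(m(L-u))}{\sinh(mL)}\;.
\end{equation}
Since $v=-D\,\partial_uG$ and $2y=-D\,\partial_LG$, it follows that
\begin{align}
v/D&=Z'(l_2)-Z'(l_1)=2\sum_{m\ge1}\frac{m\sinh(m\de)\sinh(m(L-u))}{\sinh(mL)}\;,
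\label{vser}\\
y/D&=\sum_{m\ge1}\frac{m\sinh(m\de)\cosh(mu)}{\sinh^2(mL)}\;.\label{yser}
\end{align}
In particular $v\ge0$ and $y>0$.

\subsection{An auxiliary scalar problem with a shift}

Let $k(z)=D\big(Z'(z)-Z'(l_2)\big)$, so that $k+v=D\big(Z'(z)-Z'(l_1)\big)$. We look
for a function $A$ such that
\begin{itemize}
\item $A$ is meromorphic, $2\pi\i$-periodic and real on $\R$, with poles only on
$2L\Z+2\pi\i\Z$;
\item $A(z+2L)=q^{-1}A(z)$;
\item $A(z)B(z)=k(z)\big(k(z)+v\big)$, where $B(z)=A(-z)$.
\end{itemize}
By \eqref{A4} and $\e^{2L-l_1-l_2}=q^{-1}$, a solution is
\begin{equation}\label{defA}
A(z)=D\,\e^z\phi_{l_1}(z)\phi_{l_2}(z)
=C\,\e^z\,\frac{\th(z-l_1)\th(z-l_2)}{\th(z)^2}\;,\qquad C>0\;.
\end{equation}
We introduce
\begin{equation}\label{defXF}
X=\frac{A+B+2k+v}{1-q}\qquad\text{and}\qquad F=qX+B+k=X-A-k-v\;.
\end{equation}
The relation $AB=k(k+v)$ gives $(A+k)(B+k)=(1-q)kX$. Therefore
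\begin{equation}\label{alg}
2F+v-(1+q)X=B-A\qquad\text{and}\qquad F(F+v)=X(qX+B-qA)\;.
\end{equation}

Near $z=0$ one has $A=Dz^{-2}-DGz^{-1}+A_0+\mathrm O(z)$ and
$k=-Dz^{-2}+k_0+\mathrm O(z^2)$. The coefficient of $z^{-2}$ in $AB=k(k+v)$ yields
$2A_0+2k_0+v=DG^2=1-q$. Hence $X$ is even and holomorphic for $|\Re z|<2L$, with
$X(0)=1$. Moreover $F-T/z$ is holomorphic at $0$.

On the lines $\Re z=0$ and $\Re z=L$ the function $k$ is real and non-negative (see
the Appendix). On the first line $B=\bar A$, and on the second $B=q\bar A$. This
gives the following boundary relations:
\begin{align}
\Re z=0:&\quad |B|^2=k(k+v),\quad \Im X=0,\quad \Im F=-\Im A,\quad
F+\bar F=(1+q)X-v\;;\label{inner}\\
\Re z=L:&\quad |B|^2=qk(k+v),\quad \Im X=\Im A,\quad \Im F=0,\quad
F(F+v)=q|X|^2\;.\label{outer}
\end{align}
On the first line $(1-q)X=2\Re B+2k+v\ge(\sqrt{k+v}-\sqrt k)^2$, so that $X\ge0$,
and $X>0$ if $v>0$. On the second line $(1-q)F=2\Re B+k+q(k+v)\ge0$. Consequently
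\begin{equation}\label{Fkappa}
F=\kappa(X)\qquad\text{on}\quad\Re z=L\;.
\end{equation}

\subsection{A lemma on signs}

Let $\cR$ be the rectangle $0<\Re z<L$, $0<\Im z<\pi$. The functions $A,B,X,F$ are
real on its horizontal sides.

\begin{lemma}\label{Lsign}
\begin{enumerate}
\item[(a)] $\Im A>0$ on the two open vertical sides of $\cR$.
\item[(b)] On the top side, $B-A\ge0$ and $B-qA\le0$.
\item[(c)] $\Im F<0$ in $\cR$. Moreover $\partial_\theta F(L+\i\theta)<0$ for
$0<\theta<\pi$, and $F\ge-v/2$ on the top side.
\item[(d)] $X$ maps $\cR$ conformally onto a Jordan domain $\Omega^+$ in the upper
half-plane. The right side goes to an arc along which $X'\ne0$, except possibly at
its ends. The other three sides go to a real segment, and
$X(L+\i\pi)<X(\i\pi)<1<X(L)$.
\end{enumerate}
\end{lemma}

\Proof
(a) Fix $\theta\in(0,\pi)$ and let $a(r)=\arg\th(r+\i\theta)$ be as in the Appendix.
By \eqref{defA} and \eqref{A5},
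\[
\arg A(\i\theta)=\theta+\pi-a(l_1)-a(l_2)\;,\qquad
\arg A(L+\i\theta)=a(L-l_1)+a(L-l_2)\;.
\]
The function $a$ is strictly decreasing, $l_j>0$ and $l_1+l_2<2L$. So \eqref{A5}
shows that both $a(l_1)+a(l_2)$ and $a(L-l_1)+a(L-l_2)$ lie in $(\theta,\pi)$. Both
arguments of $A$ therefore lie in $(\theta,\pi)$.

(b) For $z=r+\i\pi$ one has $\th(z)\in\i\R^+$, so $A<0$ and $B<0$. Further,
\[
\partial_r\ln(A/B)=2+\sum_{j=1,2}\big[Z(z-l_j)-Z(z+l_j)\big]\;.
\]
Since $Z$ increases along $\R+\i\pi$, the right-hand side decreases when $l_2$ is
replaced by the larger number $2L-l_1$. After this replacement it vanishes, because
$Z(z+2L)=Z(z)+1$. Thus $A/B$ increases from $1$ at $r=0$ to $1/q$ at $r=L$, which
gives (b).

(c) The harmonic function $\Im F$ vanishes on three sides of $\cR$ and is negative
on the left side, by (a) and \eqref{inner}. At the corner $0$ its upper limit is
non-positive, since $F-T/z$ is holomorphic and real at $0$. So $\Im F<0$ in $\cR$.
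Hopf's lemma and the Cauchy--Riemann equations give $\partial_\theta F<0$ on the
right side and $\partial_rF>0$ on the top side. Finally $A=B$ at $\i\pi$, so that
$2F(\i\pi)=(1+q)X(\i\pi)-v\ge-v$.

(d) On the open right side $\Im X>0$, by (a) and \eqref{outer}. There $|X|$ has a
strictly negative derivative, by (c) and \eqref{Fkappa}. The image of this side is
thus a Jordan arc with real endpoints. Together with a real segment it bounds a
domain $\Omega^+$. The other three sides are mapped into $\R$. By the argument
principle, each point of $\Omega^+$ has exactly one preimage in $\cR$, and no
non-real point outside $\overline{\Omega^+}$ has any. As $X$ is open, it maps $\cR$
bijectively onto $\Omega^+$. By Carath\'eodory's theorem it extends to an
orientation preserving homeomorphism of the boundaries, which gives the ordering.
\qed

\subsection{Construction of the $g$-function}

Let $\Omega$ be the interior of the union of $\overline{\Omega^+}$ and its complex
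conjugate. Let $I=[X(\i\pi),1]$, which is contained in $\Omega\cap[0,1]$. By
reflection, $X$ maps the cylinder $\{0<\Re z<L\}/2\pi\i\Z$ conformally onto
$\Omega\setminus I$.

\begin{prop}\label{Pg}
There is a continuous subharmonic function $V$ on $\C$ such that
\begin{enumerate}
\item[(i)] $V\le Q$, with equality outside $\Omega$;
\item[(ii)] $V\le W-\mu$ on $[0,1]$, with equality on $I$;
\item[(iii)] the Riesz measure of $V$ in $\Omega$ is a measure $\nu$ with support
$I$ and mass $y$.
\end{enumerate}
\end{prop}

\Proof

\step{Definition of $V$}
The form $\omega=F\,\dd X/X$ is holomorphic on the closed cylinder. Indeed, the pole
of $F$ at $0$ is cancelled by $X'(0)=0$. A zero of $X$ can only lie on the top side
of $\cR$, and there $F=0$ by \eqref{alg} and $F\ge-v/2$. The period of $\omega$ is
imaginary by real symmetry. So $V=2\Re\int\omega$ is single-valued and invariant
under conjugation, and it defines a continuous function of $X\in\overline\Omega$.

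By \eqref{Fkappa}, $\dd V=\dd Q$ along $\partial\Omega$. We fix the constant of
integration so that $V=Q$ there, and put $V=Q$ outside $\Omega$. By \eqref{inner},
$\dd V=\dd W$ along $I$. Hence $V=W-\tilde\mu$ on $I$ for some constant $\tilde\mu$.

Across the two open arcs of $\partial\Omega$ the function $V$ is $C^1$, because
$X\partial_XV=F=\kappa=X\partial_XQ$ there. Across $I$, the jump of its normal
derivative produces the Riesz measure $\dd\nu=\Im A\;\dd X/(\pi X)$, with $A$ taken
on the left side of $\cR$. This density is positive by Lemma \ref{Lsign}(a). The
four remaining points are removable and carry no mass, since $V$ is continuous.
Thus $V$ is subharmonic, and $\nu$ has mass $\frac1{2\pi\i}\oint\omega$.

\step{The inequality in (i)}
In $\Omega^+$ one has $\partial V/\partial\arg X=-2\Im F>0$, while $Q$ is radial.
From any point of $\Omega^+$, move counterclockwise along a circle centred at $0$
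until reaching $\partial\Omega$ or the negative axis. This shows that it is enough
to prove $V\le Q$ on $\Omega\cap\R^-$. That set is the image of a part of the top
side of $\cR$. There \eqref{alg} and Lemma \ref{Lsign}(b) give $F(F+v)\ge qX^2$.
Since $F\ge-v/2$, this means $F\ge\kappa$. So $V-Q$ increases with $|X|$ up to
$\partial\Omega$, where it vanishes.

\step{The inequality in (ii)}
We show that $V-W$ increases on $(0,X(\i\pi)]$. Inside $\Omega$ one has
$\dd(V-W)=(B-A)\,\dd\ln X$ by \eqref{alg}, and $B-A\ge0$. If $X(L+\i\pi)>0$, then on
$(0,X(L+\i\pi)]$ one has
\[
(V-W)'=(Q-W)'=\sqrt{v^2/X^2+4q}-(1+q)\;.
\]
This expression is non-increasing in $X$, and it equals $(B-A)/X\ge0$ at the right
endpoint.

\step{The mass of $\nu$}
Let $P=B+k+v$. On both boundary lines $|B|\le k+v$, so that $\Re P\ge0$. Also,
$P-T/z$ is holomorphic at $0$. By the minimum principle $\Re P>0$ in the cylinder,
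and $\ln P$ is single-valued there. From $(1-q)X=P(B+k)/B$ and $F=qX+B+k$ we get
\[
\omega=\dd\big(qX+P+k-v\ln P\big)-k\,\dd\ln B\;.
\]
The mass of $\nu$ is thus $-\av{kB'/B}_r$ for small $r>0$. By \eqref{defA} and
\eqref{A3},
\[
\frac{B'}B=-1+\sum_{m\ne0}\frac{\e^{-ml_1}+\e^{-ml_2}-2}{1-\e^{-2mL}}\,\e^{-mz}\;,
\qquad
\frac kD=-Z'(l_2)-\sum_{m\ne0}\frac{m\,\e^{-mz}}{1-\e^{-2mL}}\;.
\]
Taking the constant term of the product, and using
$-Z'(l)=\sum_{m\ge1}m\cosh(m(L-l))/\sinh(mL)$, we find
\[
-\frac{\av{kB'/B}_r}{D}
=-Z'(l_2)-\sum_{m\ge1}m\,\frac{\sinh ml_1+\sinh ml_2}{2\sinh^2mL}
=\sum_{m\ge1}m\,\frac{\sinh m(u+\de)-\sinh m(u-\de)}{2\sinh^2mL}\;.
\]
By \eqref{yser} this is $y/D$, which proves (iii).

\step{The constant $\tilde\mu$}
Regard $V$ as a function of $z$. Then $\partial_r\av V_r=2y$, so that
$\tilde\mu=2yL+\av W_0-\av Q_L$. The mean $\av X_r$ does not depend on $r$. Hence
\eqref{QW}, \eqref{alg} and \eqref{Fkappa} give
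\[
\av W_0-\av Q_L=\av{A-B}_L+v\big(\av{\ln(F+v)}_L-\av{\ln X}_0\big)\;.
\]
The first term is $\av A_L-\av A_{-L}=\operatorname{Res}_{z=0}A=-T$. For the second
term, let $v>0$. By \eqref{inner} and \eqref{outer},
\[
|P|^2=(1-q)(k+v)X\quad\text{on }\Re z=0\;,\qquad
|P|^2=(1-q)(k+v)(F+v)\quad\text{on }\Re z=L\;.
\]
Since $\ln P$ is holomorphic in the cylinder, $\av{\ln|P|}_0=\av{\ln|P|}_L$.
Therefore
\[
\av{\ln(F+v)}_L-\av{\ln X}_0=\av{\ln(k+v)}_0-\av{\ln(k+v)}_L=l_1\;.
\]
The last equality follows from $k+v=D\phi_{l_1}(z)\phi_{l_1}(-z)$ and \eqref{A6}.
Thus $\tilde\mu=2yL+vl_1-T=\mu$. \qed

\section{The test spaces}\label{S4}

We now turn $V$ into two-sided bounds on the eigenvalues. The scheme of the
argument is classical in the theory of widths of classes of analytic functions
\cite{FM,Pa}.

\begin{prop}\label{Peig}
For $x=\lfloor vt\rfloor$ and $N=\lfloor yt\rfloor+1$, one has
$\la_N=\e^{-t\mu+\mathrm o(t)}$.
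\end{prop}

We use the following standard fact. Let $\sigma$ be a compactly supported measure
such that $U^\sigma$ is continuous. Let $p_t$ be monic polynomials with zeros in
$\operatorname{supp}\sigma$, whose zero counting measures, divided by $t$, converge
weakly to $\sigma$. Then, locally uniformly,
\begin{equation}\label{descent}
\ln|p_t|^2\le tU^\sigma+\mathrm o(t)\ \text{ on }\C\;,\qquad
\ln|p_t|^2=tU^\sigma+\mathrm o(t)\ \text{ off }\operatorname{supp}\sigma\;.
\end{equation}
For the first bound, replace $|X-w|$ by $\max(|X-w|,\epsilon)$ and let
$\epsilon\downarrow0$, using Dini's theorem.

By Proposition \ref{Pg}, $H=V-U^\nu$ is harmonic in $\Omega$. In particular $U^\nu$
and $H$ are continuous on $\C$.

\subsection{The upper bound}

Choose $p_t$ of degree $N-1$ as in \eqref{descent}, with $\sigma=\nu$. The functions
in $\mathcal H$ that are divisible by $p_t$ form a subspace of codimension $N-1$.
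Let $f$ be such a function, with $\|f\|=1$. On $\partial\Omega$, where $V=Q$, Lemma
\ref{Lnorm} and \eqref{descent} give
\[
\ln|f/p_t|^2\le tH+\mathrm o(t)\;.
\]
By the maximum principle this bound holds throughout $\Omega$. So
$|f|^2\le\e^{tV+\mathrm o(t)}$ in $\Omega$. The same bound holds on
$[0,1]\setminus\Omega$ by Lemma \ref{Lnorm}. As $V$ is bounded on $[0,1]$,
\eqref{weight} and Proposition \ref{Pg}(ii) yield
$[f]^2\le\e^{-t\mu+\mathrm o(t)}$, uniformly in $f$. Hence
$\la_N\le\e^{-t\mu+\mathrm o(t)}$.

\subsection{The lower bound}

Take $R$ such that $\overline\Omega\subset\{|X|<R\}$. For $|X|>R$, replace $V$ by
$Q(R)+2\kappa(R)\ln(|X|/R)$. The new function is subharmonic. Its Riesz measure has
mass $\kappa(R)$ and equals $\nu+\sigma$, with $\sigma$ supported in
$\{|X|\le R\}\setminus\Omega$. By Liouville's theorem $H=U^\sigma+\mathrm{const}$
for $|X|\le R$, and $U^\sigma$ is continuous. By \eqref{descent} there are
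polynomials $b_t$ of degree $\lfloor t(\kappa(R)-y)\rfloor$ such that
\[
\ln|b_t|^2\le tH+\mathrm o(t)\ \text{ for }|X|\le R\;,\qquad
\ln|b_t|^2=tH+\mathrm o(t)\ \text{ on }I\;.
\]
Consider the $N$-dimensional space of the polynomials $f=p\,b_t$ with
$\deg p\le yt$. Put $m(p)=\max_I|p|^2\e^{-tU^\nu}$.

The function $\ln|p|^2-tU^\nu$ is subharmonic off $I$ and bounded above at infinity.
So $|p|^2\le m(p)\e^{tU^\nu}$ on $\C$. For $|X|\le R$ it follows that
$|f|^2\le m(p)\e^{tV+\mathrm o(t)}\le m(p)\e^{tQ+\mathrm o(t)}$. As
$\deg f\le t\kappa(R)$, Lemma \ref{Lnorm} gives
$\|f\|^2\le m(p)\e^{\mathrm o(t)}$.

On the other hand, $H-W=-\mu-U^\nu$ on $I$. By \eqref{weight},
\[
[f]^2\ge\e^{-t\mu-\mathrm o(t)}\int_I|p|^2\e^{-tU^\nu}\dd X\;.
\]
Given $\epsilon>0$, choose $\ell\in(0,|I|)$ such that $U^\nu$ varies by less than
$\epsilon$ on every subinterval of $I$ of length $\ell$. On such an interval $I'$,
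expansion in Legendre polynomials gives
$\max_{I'}|p|^2\le N^2\ell^{-1}\int_{I'}|p|^2$. Choose $I'$ to contain a point where
$m(p)$ is attained. The last integral over $I$ is then at least
$\ell N^{-2}\e^{-\epsilon t}m(p)$. Since $\epsilon$ is arbitrary,
$[f]^2\ge\e^{-t\mu-\mathrm o(t)}\|f\|^2$ on the whole space. Hence
$\la_N\ge\e^{-t\mu-\mathrm o(t)}$, and Proposition \ref{Peig} is proved. \qed

\section{The asymptotic behaviour of the tail probability}\label{S5}

\subsection{The equations for the parameters}

\begin{lemma}\label{Lpar}
The map $(u,L)\mapsto(v,y)$ defined by \eqref{hodo} is injective on the admissible
pairs. Its range contains every $(v,y)$ with $v\ge0$ and $y>y_*(v)$. Moreover $J>0$
at every admissible pair.
\end{lemma}

\Proof

\step{Existence}
Fix $\varrho\ge0$. For fixed $L$, \eqref{vser} and \eqref{yser} show that $v/y$
decreases strictly from $+\infty$ to $0$ as $u$ runs through $(\de,L]$. So
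$v/y=\varrho$ defines a continuous curve $u=u(L)$, $L>\de$. For $y>0$, the condition
$y>y_*(v)$ is equivalent to $S>\sqrt{1-q}$, where $S=\sqrt y+\sqrt{v+y}$. By the
intermediate value theorem, it suffices to show that along the curve
$S\to\sqrt{1-q}$ as $L\downarrow\de$ and $S\to\infty$ as $L\to\infty$.

As $L\downarrow\de$, both $l_1$ and $l_2$ tend to $0$. By \eqref{G},
$G-l_1^{-1}-l_2^{-1}$ is analytic in $(l_1,l_2)$ near the origin. In these
coordinates $v+y=-D\,\partial_{l_1}G$ and $y=-D\,\partial_{l_2}G$. Thus
$S=\sqrt D\,\big(l_1^{-1}+l_2^{-1}+\mathrm o(1)\big)\to\sqrt{1-q}$.

Next, the first expression in \eqref{G} gives
\[
y/D=\sum_{n\in\Z}|n|\,|g'(u+2nL)|\;,\qquad
(v+y)/D=\sum_{n\in\Z}|n+1|\,|g'(u+2nL)|\ge|g'(u)|\;.
\]
The first sum tends to $0$ as $L\to\infty$. Since $v=\varrho y$, this forces
$g'(u)\to0$, that is, $u\to\infty$. Also $g(w+s)\le\e^{-s}g(w)$ for $w>\de$ and
$s\ge0$, so that $G\le2g(u)/(1-\e^{-2L})$. Hence, for some $c>0$,
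$v+y\ge c\,|g'(u)|/g(u)^2=c\sinh u/\sinh\de\to\infty$.

\step{Uniqueness}
Suppose that two admissible pairs give the same $(v,y)$. By Proposition \ref{Peig}
they give the same $\mu$. Let $V$ and $V'$ be their $g$-functions. By Proposition
\ref{Pg}, $V'\le V$ on $I$ and outside $\Omega$. The difference $V'-V$ is
subharmonic in $\Omega\setminus I$, so $V'\le V$ everywhere. By symmetry $V=V'$. Now
$\Omega\setminus I$ is the largest open set on which $V$ is harmonic, and its
conformal modulus determines $L$. The ratio $v/y$ then determines $u$.

\step{Positivity}
Regard $G$ as a function of $(u,L,\de)$. From $T=DG$ we get
\[
-J/D=\big(1+u\partial_u+L\partial_L+\de\partial_\de\big)G
-\de\big(\partial_u+\partial_L+\partial_\de\big)G\;.
\]
The first term is the derivative at $s=1$ of
\[
s\,G(su,sL,s\de)=\sum_{n\in\Z}\int_{|u+2nL|-\de}^{|u+2nL|+\de}
\frac{s^2\,\dd r}{4\sinh^2(sr/2)}\;,
\]
and is therefore negative. The derivation $\partial_u+\partial_L+\partial_\de$
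annihilates $l_1$ and $l_2$. By \eqref{A3}, $Z(l)$ increases with $L$ at fixed $l$.
So $(\partial_u+\partial_L+\partial_\de)G>0$ by \eqref{G}, and $J>0$. \qed

\subsection{Proof of Theorem \ref{main}}

The claims on \eqref{hodo} and on the sign of $J$ are contained in Lemma \ref{Lpar}.
Fix $v\ge0$ and $y>y_*(v)$. Take first $x=\lfloor vt\rfloor$ and
$N\le yt+1$. By Proposition \ref{Peig} and the monotonicity of the eigenvalues,
$\la_N\ge\e^{-Ct}$ for some $C$ and all large $t$. Since $\la_j\le q^{j-1}$,
\[
\la_1\cdots\la_N\le e_N\le\la_N^N\prod_{j\ge1}\Big(1+\frac{\la_j}{\la_N}\Big)
\le2^N\la_1\cdots\la_N\prod_{j>N}\big(1+\min(1,q^{j-1}\e^{Ct})\big)\;.
\]
The last product is $\e^{\mathrm O(t)}$. Together with \eqref{sandwich}, this gives
\begin{equation}\label{sum}
-\frac1{t^2}\ln\PP\big[h_t(x)\ge N\big]=\int_0^{N/t}J_t(y')\,\dd y'+\mathrm O(1/t)\;,
\end{equation}
where $J_t(y')=-t^{-1}\ln\big(q^{1-j}\la_j\big)$ with $j=\lfloor y't\rfloor+1$.

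On the range of integration $0\le J_t\le C$. For $y'>y_*(v)$, Lemma \ref{Lpar} and
Proposition \ref{Peig} show that $J_t(y')$ converges to $\mu-2\de y'=J(v,y')$. For
$0<y_0<y_*(v)$, the law of large numbers \eqref{LLN} and \eqref{sum} show that
$\int_0^{y_0}J_t\to0$. By boundedness the same holds for $\int_0^{y_*(v)}J_t$.
Dominated convergence in \eqref{sum}, with $N=\lceil yt\rceil$, now proves
\eqref{LDP} for $x=\lfloor vt\rfloor$. The general case follows from
$|h_t(x)-h_t(x')|\le|x-x'|$ and the continuity of $\Phi$ in $y$.

Finally, \eqref{vser} shows that $v=0$ exactly when $u=L$. In that case
$2y=\frac{\dd}{\dd L}T(L,L)$. By Lemma \ref{Lpar} and its proof, this continuous
function of $L$ is injective and tends to $+\infty$, so it is increasing. Thus
$T(L,L)$ is convex, and the critical value $J(0,y)$ is the supremum stated in the
theorem. \qed

\appendix
\section{Some properties of the theta function}

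For $L>0$ we use Jacobi's odd theta function in the form
\[
\th(z)=\sinh\frac z2\,\prod_{n\ge1}\big(1-\e^{z-2nL}\big)\big(1-\e^{-z-2nL}\big)\;.
\]
It has simple zeros on $2L\Z+2\pi\i\Z$, it is positive on $(0,2L)$, and it takes
values in $\i\R^+$ on $\R+\i\pi$. It satisfies
\begin{equation}\label{A1}
\th(-z)=\th(z+2\pi\i)=-\th(z)\;,\qquad\th(z+2L)=-\e^{z+L}\th(z)\;.
\end{equation}
Its logarithmic derivative $Z$ is odd, and
\begin{equation}\label{A2}
Z(z)=\lim_{n_0\to\infty}\sum_{|n|\le n_0}\frac12\coth\frac{z+2nL}2\;,\qquad
Z(z+2L)=Z(z)+1\;.
\end{equation}
In particular $Z$ increases along $\R+\i\pi$. For $0<\Re z<2L$,
\begin{equation}\label{A3}
Z(z)=\frac12+\sum_{m\ne0}\frac{\e^{-mz}}{1-\e^{-2mL}}
=\frac12\coth\frac z2-2\sum_{m\ge1}\frac{\sinh mz}{\e^{2mL}-1}\;.
\end{equation}
Up to an additive constant, $-Z'$ is the Weierstrass function with periods $2L$ and
$2\pi\i$. It is real and decreasing along the path $0\to L\to L+\i\pi\to\i\pi\to0$,
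and its minimum on $(0,2L)$ is attained at $L$. Hence $Z'(z)\ge Z'(l)$ for
$0<l<2L$ and $\Re z\in\{0,L\}$.

For $0<l<2L$, the function $\phi_l(z)=\th'(0)\th(l-z)/(\th(l)\th(z))$ is
$2\pi\i$-periodic and satisfies
\begin{equation}\label{A4}
\phi_l(z+2L)=\e^{-l}\phi_l(z)\;,\quad\phi_l(z)\phi_l(-z)=Z'(z)-Z'(l)\;,\quad
\phi_l(z)=\frac1z-Z(l)+\mathrm O(z)\;.
\end{equation}
Both sides of the middle identity are elliptic, with the same principal part and a
common zero at $l$.

For $0<\theta<\pi$, let $a(r)$ be the continuous branch of $\arg\th(r+\i\theta)$
with $a(0)=\pi/2$. By \eqref{A2},
$a'(r)=-\frac12\sum_n\sin\theta/(\cosh(r+2nL)-\cos\theta)$. This function is
negative, even and $2L$-periodic, and its integral over a period is $\theta-\pi$.
Therefore
\begin{equation}\label{A5}
a(r)+a(-r)=\pi\;,\qquad a(r)+a(2L-r)=\theta\;.
\end{equation}
Finally, Jensen's formula applied to each factor of $\th$ gives
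\begin{equation}\label{A6}
\av{\ln|\th|}_r=|r|/2-\ln2\qquad\text{for}\quad|r|\le2L\;.
\end{equation}

\end{document}
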